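\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\ca{{\mathcal A}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\hf{{\tfrac12}}
\def\thf{{\tfrac32}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the asphericity of conjugate arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $K(\pi,1)$ property of a complex hyperplane arrangement
is not determined by its intersection lattice. This settles a problem of
Falk and Randell. Our examples are pairs of Galois-conjugate arrangements
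in $\C^3$, each obtained from a supersolvable arrangement by deleting one
plane. For one member of the pair, the kernel of the resulting map of
fundamental groups is freely generated by meridians, and the complement
is aspherical. For the other, the second homotopy group of the complement
is non-zero. Consequently, the asphericity of a smooth affine surface over
a number field can depend on the embedding of that field in $\C$.
\end{abstract}

\maketitle

\section{Definitions and statements of results}
\label{sec:intro}

\subsection{Aspherical arrangements}
Let $\ca$ be a central arrangement of hyperplanes in $\C^\ell$. We write
$X(\ca)$ for its complement and $L(\ca)$ for its intersection lattice, and
refer to \cite{OT} for background. One calls $\ca$ a
\emph{$K(\pi,1)$ arrangement} if $X(\ca)$ is aspherical. Simplicial
arrangements \cite{De}, supersolvable arrangements \cite{FR85,Te}, and
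reflection arrangements \cite{Bes} have this property. Generic
arrangements of more than $\ell\ge3$ hyperplanes do not \cite{Ha}.
The following is one of the basic problems of the subject; see
the surveys of Falk and Randell \cite{FR86,FR00}.

\begin{question}
\label{q:main}
Suppose $L(\ca)\cong L(\ca')$ and $\ca$ is a $K(\pi,1)$ arrangement.
Must $\ca'$ be a $K(\pi,1)$ arrangement?
\end{question}

The answer is yes for hypersolvable arrangements, since these are
$K(\pi,1)$ exactly when they are supersolvable \cite{PS}. The rational
analogue also has a positive answer: by \cite{PY}, being a rational
$K(\pi,1)$ amounts to the Koszul property of the Orlik--Solomon algebra.
(That property was recently shown to be weaker than supersolvability
\cite{LLM}.) In the other direction, Rybnikov \cite{Ry} proved that the
lattice does not determine the fundamental group. Galois-conjugate
arrangements with different groups were found in \cite{ACGM}; see
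\cite{Su} for recent work on such questions. To our knowledge, no earlier
pair has been shown to differ in asphericity.

\subsection{Main result}
Put $\zeta=e^{2\pi i/99}$, and consider the following subsets of $\Z/99$:
\[
A=\{a: 9\nmid a\},\qquad B^+=\{0,1,2,\dots,8\},\qquad
B^-=\{0,10,20,\dots,80\}.
\]

\begin{definition}
For $n\ge1$, let $\ca_n^{\pm}$ be the arrangement of $196n+2$ planes in
$\C^3$ defined by the polynomial
\[
Q_n^{\pm}=yz\,(x^{99n}-z^{99n})\prod_{a\in A}(y^n-\zeta^az^n)
\prod_{b\in B^{\pm}}(y^n-\zeta^bx^n).
\]
\end{definition}

\begin{theorem}
\label{th:main}
The arrangements $\ca_n^{\pm}$ have the following properties.
\begin{enumerate}
\item For every $n$, they are Galois-conjugate. In particular,
$L(\ca_n^+)\cong L(\ca_n^-)$.
\item For all sufficiently large $n$, the complement $X(\ca_n^+)$ is
aspherical.
\item For every $n$, we have $\pi_2(X(\ca_n^-))\ne0$.
\end{enumerate}
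\end{theorem}

Thus Question \ref{q:main} has a negative answer. Every arrangement of
rank at most $2$ is $K(\pi,1)$, so the rank of these examples is as small
as possible.

\begin{corollary}
\label{cor:ranks}
For each $\ell\ge3$, there are two arrangements of rank $\ell$ with
isomorphic intersection lattices, exactly one of which is $K(\pi,1)$.
\end{corollary}

\subsection{Comparison with a supersolvable arrangement}
Part of the proof resembles work of Denham and Suciu \cite{DS}. They compare
a hypersolvable arrangement with a supersolvable one, and record the
difference in a single module, the homotopy module. Under suitable
hypotheses, the kernel of the map from the homotopy Lie algebra to the
holonomy Lie algebra is free on that module. For generic slices, the
module is the graded version of the first non-vanishing higher homotopy
group.

Those graded objects depend only on the lattice; our
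comparison is between groups. Adding the plane $x=0$ to $\ca_n^{\pm}$
gives a supersolvable arrangement, whose group maps onto the group of
$\ca_n^\pm$. In Section \ref{sec:model} we express $\pi_2$ in terms of the
kernel and a permutation module spanned by meridians. If the kernel is
free on those meridians, then $\pi_2$ vanishes.

Freeness of this kind goes back to Cohen and Lyndon \cite{CL}. We obtain
it from the theory of large powers of Dehn twists, developed by Dahmani
\cite{Da} and by Clay, Mangahas and Margalit \cite{CMM}. This reduces
part (2) of the theorem to finding the stabilizer of one curve under the
braid monodromy, which we do in Section \ref{sec:stab}. That computation
is the main new ingredient. It uses the cyclic order of the roots of
unity, which Galois conjugation does not preserve. Part (3) is proved by
finding a subgroup $\Z^3$, the same obstruction that underlies the simple
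triangle test of \cite{FR86}.

Our argument does not give an explicit bound for $n$ in part (2), and the
examples are not real. The following remains open.

\begin{question}
Does the lattice determine the $K(\pi,1)$ property among complexified
real arrangements?
\end{question}

\section{The supersolvable model}
\label{sec:model}

In this section, $B$ denotes either $B^+$ or $B^-$, and we drop the
superscripts.

\subsection{A fibration and its monodromy}
Let $X_n=\{(x,y)\in\C^2: Q_n(x,y,1)\ne0\}$, so that
$X(\ca_n)\cong X_n\times\C^*$. As a smooth affine surface, $X_n$ has the
homotopy type of a $2$-complex. It is therefore aspherical if and only if
$\pi_2(X_n)=0$. Set
\[
V_n=X_n\cap\{x=0\},\qquad Y_n=X_n\setminus V_n .
\]
Let $\widetilde A,\widetilde B\subset\Z$ be the preimages of $A$ and $B$.
Substituting $x=e^{2\pi is/(99n)}$ and $y=e^{2\pi it/(99n)}$, we find
\begin{equation}
\label{eq:Y}
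Y_n=\{(s,t)\in(\C/99n\Z)^2:\ s\notin\Z,\ t\notin\widetilde A,\
t-s\notin\widetilde B\}.
\end{equation}
The punctures $t=a$ and $t=s+b$ can collide only when $s\in\Z$. Hence the
projection $(s,t)\mapsto s$ is a fiber bundle. Its base and fiber are
punctured cylinders, so $Y_n$ is aspherical. Moreover, $Y_n$ is a regular
cover of $Y=Y_1$, with group $(\Z/n)^2$.

Let $S=(\C/99\Z)\setminus\Z$ be the base of the bundle $Y\to S$. Choose the
base point $(s_0,t_0)=(2i,-i)$, let $E$ be the fiber over $s_0$, and put
$G=\pi_1(Y)$. There is an exact sequence
\[
1\longrightarrow\pi_1(E)\longrightarrow G\longrightarrow\pi_1(S)
\longrightarrow1 .
\]
Let $w\subset E$ be the circle $\im t=1$. The nine punctures $s_0+b$ and
the end $y=0$ lie above $w$. Let $E^-$ be the part of $E$ below $w$. Let
$\gamma\in G$ be the loop along which $s$ runs from $s_0$ to $s_0+99$,
with $t=t_0$, and let $\bar\gamma$ be its image in $\pi_1(S)$.

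The set
\[
U=\{(s,t)\in Y:\ \im s>1,\ \im t<\hf\im s\}
\]
is a punctured tubular neighborhood of $V_1$, and its preimage in $Y_n$ is
a punctured tubular neighborhood of $V_n$. Its fundamental group is the
subgroup
\[
P=\langle\gamma\rangle\times\pi_1(E^-)\ \le\ G .
\]

A loop in $Y$ moves the points $a$, $s+b$ and $t$ on the cylinder, keeping
them distinct. This gives a homomorphism from $G$ to the pure mapping class
group of the punctured sphere $\Sigma=E\setminus\{t_0\}$. The subgroup
$\pi_1(E)$ acts by pushing the point $t_0$; see \cite{FM}. Forgetting $t_0$
recovers the monodromy action of $\pi_1(S)$ on $E$. The loop $\gamma$
rotates the nine punctures above $w$ through a full turn, so it acts as a
Dehn twist about $w$ or its inverse.

\subsection{The module of meridians}
Fix $n$, and let $N$ be the normal closure of $\gamma^n$ in $G$. Let
$M=\Z[N\backslash G/P]$ be the free abelian group on the double cosets.

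\begin{lemma}
\label{lem:seq}
We have $\pi_1(X_n)=\pi_1(Y_n)/N$, and there is an exact sequence
\[
H_2(N,\Z)\longrightarrow\pi_2(X_n)\longrightarrow M
\stackrel{\partial}{\longrightarrow}H_1(N,\Z),
\qquad \partial(NgP)=[g\gamma^ng^{-1}].
\]
\end{lemma}

\begin{proof}
The group $P$ contains $\gamma$ and a loop parallel to $w$, so it maps onto
$G/\pi_1(Y_n)=(\Z/n)^2$. Since $P$ centralizes $\gamma$, it follows that $N$
is also the normal closure of $\gamma^n$ in $\pi_1(Y_n)$. Now $\gamma^n$ is
a meridian of the connected divisor $V_n$. This gives the first claim.

Let $\widetilde X$ be the universal cover of $X_n$, and let
$\widetilde Y\subset\widetilde X$ be the preimage of $Y_n$. Then
$\widetilde Y$ is the cover of $Y$ with fundamental group $N$, so it is a
$K(N,1)$. The components of the smooth divisor
$\widetilde X\setminus\widetilde Y$ correspond to the components of the
preimage of $U$ in $\widetilde Y$, hence to the double cosets $NgP$. By the
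Thom isomorphism, $H_2(\widetilde X,\widetilde Y)=M$, and the connecting
map sends each component to its meridian. Since
$H_2(\widetilde X)=\pi_2(X_n)$, the homology sequence of the pair is the
required sequence.
\end{proof}

\subsection{A freeness criterion}
For an essential simple closed curve $v$ on a surface, let $d_v$ be the
annular projection distance of Masur and Minsky \cite{MM}. If $T_v$ is the
Dehn twist about $v$, and $v'$ intersects $v$ essentially, then
\begin{equation}
\label{eq:twist}
d_v(v',T_v^kv')\ge|k|-C\qquad\text{for all $k\in\Z$},
\end{equation}
where $C$ is a universal constant.

A family of pairwise intersecting curves, with these distances, satisfies
the projection axioms of Bestvina, Bromberg and Fujiwara \cite{BBF}. The
theorem on spinning families \cite[Theorem 1.6]{CMM}, applied to the
resulting projection complex, reads as follows. A second proof is given in
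\cite{BD}.

\begin{theorem}[Clay--Mangahas--Margalit]
\label{th:spin}
Let a group $G$ act on a surface of finite type by mapping classes. Let
$\mathcal Y$ be a $G$-invariant set of isotopy classes of essential simple
closed curves, any two of which intersect. Then there is a constant $L$
with the following property. Suppose that subgroups
$R_v\le\operatorname{Stab}_G(v)$, for $v\in\mathcal Y$, satisfy
\begin{enumerate}
\item $gR_vg^{-1}=R_{gv}$ for all $g\in G$;
\item $d_v(v',hv')\ge L$ for all $v'\in\mathcal Y\setminus\{v\}$ and all
$h\in R_v\setminus\{1\}$.
\end{enumerate}
Then the subgroup $N$ generated by the $R_v$ is the free product of the
subgroups $R_v$, where $v$ runs over a suitable set of representatives
for the $N$-orbits in $\mathcal Y$.
\end{theorem}

\begin{prop}
\label{prop:crit}
Suppose the only elements of $\pi_1(S)$ that fix the isotopy class of $w$
in $E$ are the powers of $\bar\gamma$. Then $X_n$ is aspherical for all
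sufficiently large $n$.
\end{prop}

\begin{proof}
We first show that the stabilizer in $G$ of the curve $w\subset\Sigma$ is
$P$. Clearly $P$ fixes $w$. Conversely, suppose $g$ fixes $w$. By
hypothesis, $g=f\gamma^k$ for some $f\in\pi_1(E)$. The point-push along $f$
then fixes $w$, so the automorphism it induces on $\pi_1(E,t_0)$ preserves
$\pi_1(E^-,t_0)$. That automorphism is conjugation by $f^{\pm1}$. The
subgroup $\pi_1(E^-)$ is a non-trivial free factor of $\pi_1(E)$, so it is
its own normalizer. Hence $f\in\pi_1(E^-)$, and $g\in P$.

Let $\mathcal Y\cong G/P$ be the orbit of $w$. All curves in $\mathcal Y$
induce the same partition of the punctures of the sphere $\Sigma$. Two
disjoint such curves would bound an unpunctured annulus, and so be
isotopic. Thus any two members of $\mathcal Y$ intersect.

Since $P$ centralizes $\gamma$, the subgroups
$R_{gw}=\langle g\gamma^ng^{-1}\rangle$ are well defined. They satisfy
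condition (1) of Theorem \ref{th:spin}. By \eqref{eq:twist}, they satisfy
condition (2) as soon as $n\ge L+C$. For such $n$, the group $N$ is free,
with a basis consisting of one element $g\gamma^ng^{-1}$ for each double
coset $NgP$. Therefore $H_2(N,\Z)=0$ and $\partial$ is injective.
Lemma \ref{lem:seq} gives $\pi_2(X_n)=0$.
\end{proof}

\section{The stabilizer of a curve}
\label{sec:stab}

In this section, $B=B^+$. Our goal is to verify the hypothesis of
Proposition \ref{prop:crit}.

\subsection{Words and bridges}
We unroll the cylinder, and keep just one lift of each moving puncture.
Call the multiples of $9$ \emph{holes}, and the other integers
\emph{posts}. For $s\in\C\setminus\Z$, call the points $\tau_j=s+j$, with
$0\le j\le8$, \emph{teeth}. We follow a closed curve in the complement of
the posts and teeth, as it is carried along by the motion of $s$.

If $\im s>0$, draw a vertical ray upward from each tooth and downward from
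each post. If $\im s<0$, do the opposite. The complement of the rays is
simply connected. Hence the free homotopy class of a closed curve is
recorded by a cyclically reduced word in letters $p^{\pm}$. Here $p$ is a
post or a tooth, $p^+$ stands for crossing the ray of $p$ from left to
right, and $p^-$ is its inverse. We regard cyclic words as periodic,
doubly infinite words. The word does not change while $s$ stays in one
open half-plane.

Now let $s$ cross the real axis at a point of $\hf+\Z$. At that moment,
the posts and teeth are distinct real numbers. Each of them carries an
\emph{old} ray, from the half-plane that $s$ is leaving, and a \emph{new}
ray pointing the other way. The punctured plane retracts onto a graph with
one vertex for each vertical strip between consecutive punctures, and one
edge for each ray. The old edges form a line, and so do the new edges.

The letter $p^+$ has its \emph{entrance} in the strip immediately to the
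left of $p$, and its \emph{exit} in the strip immediately to the right.
For $p^-$ these are reversed. Given two consecutive letters of the old
word, their \emph{bridge} is the monotone path of new edges from the exit
of the first to the entrance of the second. A bridge may be empty.

\begin{lemma}
\label{lem:bridge}
Inserting the bridges between the letters of the old word gives a reduced
edge path representing the curve. Moreover:
\begin{enumerate}
\item The new word is the concatenation of the bridges, with no
cancellation.
\item Between two consecutive new letters, the path runs monotonically
along old edges.
\item Suppose a bridge contains $p^+$, and starts from an old letter at a
point other than $p$. Then the new letter preceding this $p^+$ is at a
point to the left of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The new edges form a maximal tree, so the path represents the curve. It is
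reduced because the old word is. A reduced path in a line is monotone,
which gives (2). If two consecutive new letters cancelled, the old edges
between them would form a closed reduced path in a line. There would then
be no such edges, and the whole path would not be reduced. This proves (1).

Claim (3) is clear unless $p^+$ is the first letter of its bridge. In that
case, the old edge before it ends just to the left of $p$ and does not
belong to $p$, so it is traversed to the right. By (2), the preceding new
letter exits at the start of a rightward run of old edges ending with this
one. So it lies at, or to the left of, the first point of that run.
\end{proof}

Consider a path of $s$ that starts in the upper half-plane and crosses the
real axis successively at $s_1,s_2,\ldots\in\hf+\Z$, where
$s_{i+1}\ne s_i$. Start with the curve $c$ that encircles the nine teeth.
Its word is
\[
W_0=\tau_0^+\tau_1^+\cdots\tau_8^+ .
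\]
Let $W_i$ be the word just after the $i$-th crossing. ``At time $i$'' will
refer to the word $W_i$, with the teeth at the points $s_i+j$. We shall
prove that $W_i$ contains the letter of a post for every $i\ge1$.

\subsection{Guards}
Fix a tooth $b$ among $\tau_1,\dots,\tau_7$. Let $\xi$ be its position at
time $i$. Let $\lambda$ and $\rho$ be the neighboring teeth, at $\xi-1$
and $\xi+1$. A hole is \emph{adjacent} to $b$ if it equals $\xi\pm\hf$.
Given an occurrence of $b$ in the word, say $W_i=u\,b^{\pm}v$, we call the
left-infinite words $u$ and $v^{-1}$ its two \emph{approaches}.

\begin{definition}
\label{def:guard}
The tooth $b$ is a \emph{right guard} at time $i$ if some occurrence of
$b^{\pm}$ in $W_i$ is in one of the following three states.
\begin{enumerate}
\item[(I)] Each approach ends with $(\xi-\hf)^+$ or $(\xi+\hf)^-$.
If $\xi-\hf$ is a hole, we also require:

$(*)$ in each approach, the letter before the last is either a tooth not
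to the right of $\rho$, or a post letter whose exit is to the left of
$\xi+\hf$.

\item[(II)] A hole is adjacent to $b$, and both approaches end with $p^+$
for the same point $p$. Either $p=\lambda$, or else $p=\xi-\thf$ and
$\xi-\hf$ is a hole. In each approach, the letter before the last is at a
point to the left of $p$.

\item[(III)] The point $\xi+\hf$ is a hole. Each approach ends with a word
$f\,V\rho^{\pm}$, where $f$ is the letter of a post $\le\xi+\thf$, and $V$
is a possibly empty word in the letters of $b$ and $\rho$.
\end{enumerate}
A \emph{left guard} is defined by the mirror-image conditions, in which
left and right, and hence the signs $+$ and $-$, are exchanged.
\end{definition}

A guard with no adjacent hole is necessarily in state (I).

\begin{lemma}
\label{lem:step}
Let $b$ be a right guard at time $i$, and put $d=s_{i+1}-s_i$. If $b$ is in
state {\rm (I)}, or if $d\ge-6$, then $b$ is a right guard at time $i+1$.
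\end{lemma}

\begin{proof}
Put $\xi'=\xi+d$. Bridges are computed at time $i+1$, when $\lambda$, $b$,
$\rho$ are at $\xi'-1$, $\xi'$, $\xi'+1$.

In every case below, the last letters of the two approaches exit on the
same side of $b$ at time $i+1$. Hence exactly one of the two bridges
adjoining the given occurrence crosses $b$. This produces an occurrence of
$b$ in $W_{i+1}$. Each of its approaches consists of the bridges within an
old approach, followed by the monotone run from the exit of the last old
letter up to, but not including, $b$. We call this the \emph{final run}.
It therefore suffices to follow one approach. We use repeatedly that
distinct holes are at least $9$ apart.

\smallskip
\noindent\emph{State} (I). The last letter exits between $\xi-\hf$ and
$\xi+\hf$.

(a) Suppose $d>0$ and $\xi'-\hf$ is a post. The final run ends with
$(\xi'-\hf)^+$, and we are in state (I).

(b) Suppose $d>0$ and $\xi'-\hf$ is a hole. The final run ends with
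$\lambda^+$. This is clear if $d\ge2$. If $d=1$, then $\xi+\hf$ is a hole,
so the last old letter is $(\xi-\hf)^+$, which exits to the left of
$\lambda$. By Lemma \ref{lem:bridge}(3), we are in state (II), with
$p=\lambda$.

(c) Suppose $d<0$ and $\xi'+\hf$ is a post. The final run ends with
$(\xi'+\hf)^-$. We check $(*)$. If $d\le-2$, or if the last old letter is
$(\xi+\hf)^-$, then the final run ends with $\rho^-(\xi'+\hf)^-$, and $(*)$
holds. Otherwise, $d=-1$ and the last old letter is $(\xi'+\hf)^+$. By
Lemma \ref{lem:bridge}(2), the preceding new letter then exits to the left
of $\xi'+\hf$, and $(*)$ holds again. We are in state (I).

(d) Suppose $d<0$ and $\xi'+\hf$ is a hole. If $d\le-2$, the final run
ends with $(\xi'+\thf)^-\rho^-$. If $d=-1$, then $\xi-\hf$ is a hole, so
the last old letter is $(\xi+\hf)^-=(\xi'+\thf)^-$. By $(*)$, the old
letter before it exits to the left of $\xi'+\thf$ at time $i+1$. The bridge
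between these two letters thus ends with $(\xi'+\thf)^+$, and the final run
is $\rho^-$. Either way, we are in state (III).

\smallskip
\noindent\emph{State} (II), \emph{with $p=\lambda$.} Let $q$ be the letter
before the last.

(e) Suppose $\xi'-\hf$ is a post. The final run is $(\xi'-\hf)^+$, and we
are in state (I).

(f) Suppose $\xi'-\hf$ is a hole. Then $d>0$: for $-6\le d<0$, the point
$\xi'-\hf$ is at distance between $1$ and $7$ from the hole $\xi\pm\hf$.
Now $q$ is a post $\le\xi-\thf$, or a tooth to the left of $\lambda$. In
both cases it lies to the left of the post $\xi'-\thf$. The bridge from $q$
to $\lambda^+$ therefore ends with $(\xi'-\thf)^+$, and the final run is
empty. By Lemma \ref{lem:bridge}(3), we are in state (II), with
$p=\xi'-\thf$.

\smallskip
\noindent\emph{State} (II), \emph{with $p=\xi-\thf$.} Here $\xi-\hf$ is a
hole. Again let $q$ be the letter before the last.

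(g) Suppose $d>0$. The final run contains $\lambda^+$. If $\xi'-\hf$ is a
post, the run ends with $(\xi'-\hf)^+$, and we are in state (I). If not, it
ends with $\lambda^+$, and we are in state (II) by
Lemma \ref{lem:bridge}(3).

(h) Suppose $d=-1$. Then $p=\xi'-\hf$ lies between $\lambda$ and $b$, and
the final run is empty. The letter $q$ is a post $\le p-1$, or a tooth to
the left of $\lambda$. So the bridge from $q$ to $p^+$ ends with
$\lambda^+$. The hole $\xi'+\hf$ is adjacent to $b$. By
Lemma \ref{lem:bridge}(3), we are in state (II), with last letter
$\lambda^+$.

(i) Suppose $-6\le d\le-2$. Both $\xi'-\hf$ and $\xi'+\hf$ are posts, and
$\xi'+\hf\le p$. The final run ends with $(\xi'+\hf)^-$, and we are in
state (I).

\smallskip
\noindent\emph{State} (III). We first record an observation. Suppose $d>0$
and the last old letter is $\rho^-$. The letter before it is $f$,
$b^{\pm}$ or $\rho^-$, and each of these exits to the left of $\rho$ at
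time $i+1$. Hence
\begin{equation}
\label{eq:rho}
\text{the bridge leading to the last letter $\rho^-$ ends with $\rho^+$.}
\end{equation}

(j) Suppose $\xi'+\hf$ is a post. The final run ends with $(\xi'+\hf)^-$.
We must check $(*)$ when $\xi'-\hf$ is a hole. As in (f), this forces
$d>0$. If the last old letter is $\rho^+$, the final run is
$\rho^-(\xi'+\hf)^-$. If it is $\rho^-$, the new approach ends with
$\rho^+(\xi'+\hf)^-$, by \eqref{eq:rho}. So we are in state (I).

(k) Suppose $\xi'+\hf$ is a hole. Then $d$ is a non-zero multiple of $9$,
so $d\ge9$. The bridge leaving $f$ contains $(\xi'-\hf)^+$. All later new
letters of the approach belong to $b$ or $\rho$, since no post separates
these two teeth. If the last old letter is $\rho^+$, the final run is
$\rho^-$. If it is $\rho^-$, the final run is empty, and the new approach
ends with $\rho^+$, by \eqref{eq:rho}. So we are in state (III).

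\smallskip
In each case, the new state, and the point $p$ in state (II), depend only
on data common to the two approaches. This completes the proof.
\end{proof}

A right guard may be lost in a long move to the left. When that happens,
a left guard supplies a new one.

\begin{lemma}
\label{lem:guards}
At every time $i\ge1$, one of $\tau_1,\tau_3$ is a left guard, and one of
$\tau_5,\tau_7$ is a right guard. The word $W_i$ contains the letter of a
post.
\end{lemma}

\begin{proof}
We make two preliminary remarks. First, at any time, at least one of
$\tau_5,\tau_7$ has no adjacent hole. If a bridge passes across such a
tooth and both neighboring posts, then that tooth is a right guard, in
state (I). The same holds for $\tau_1,\tau_3$ and left guards.

Second, a tooth in $\{\tau_1,\tau_3\}$ and a tooth in $\{\tau_5,\tau_7\}$
are at distance between $2$ and $6$. They cannot both have an adjacent
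hole, since those holes would be at distance between $1$ and $7$. So,
whenever both guards exist, one of them is in state (I). The last assertion
of the lemma therefore follows from the first.

We prove the first assertion by induction. At time $1$, the bridge from
$\tau_8^+$ to $\tau_0^+$ passes across all the teeth and all the posts
between them. By the first remark, both guards exist.

Suppose both exist at time $i$, and put $d=s_{i+1}-s_i$. By symmetry, it is
enough to find a right guard at time $i+1$. Lemma \ref{lem:step} provides
one, unless $d\le-7$ and the present right guard is not in state (I). In
that case, the left guard $\tau_j$ is in state (I), where $j\in\{1,3\}$.
The last letter of one of its approaches exits to the right of
\[
s_i+j-\hf\ \ge\ s_{i+1}+7+\hf .
\]
The bridge from this letter to $\tau_j$ runs left as far as $s_{i+1}+j$. It
passes across every puncture in the interval
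$[s_{i+1}+5-\hf,\ s_{i+1}+7+\hf]$. By the first remark, $\tau_5$ or
$\tau_7$ is a right guard at time $i+1$.
\end{proof}

\subsection{Return to the cylinder}

\begin{prop}
\label{prop:stab}
For $B=B^+$, the stabilizer in $\pi_1(S)$ of the isotopy class of $w$ in
$E$ is generated by $\bar\gamma$.
\end{prop}

\begin{proof}
Let $\varphi\in\pi_1(S)$ fix $w$. After multiplying by a power of
$\bar\gamma$, we may assume that $\varphi$ lifts to a closed loop in
$\C\setminus\Z$. Suppose this loop is not null-homotopic. The space
$\C\setminus\Z$ is homotopy equivalent to a graph with two vertices, the
open half-planes, and one edge for each point of $\hf+\Z$. So the loop can
be chosen to cross the real axis at half-integers $s_1,\dots,s_{2k}$, with
$k\ge1$ and $s_{i+1}\ne s_i$.

The curve $c$ around the nine teeth projects to a curve in $E$ lying above
$w$. The monodromy of $\varphi$ fixes $w$ and each puncture, so the image
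of this curve can be isotoped to lie above $w$. Lift to the plane, and fill
in all the lifts of the moving punctures except $\tau_0,\dots,\tau_8$. We
find that the curve obtained by carrying $c$ around the loop is homotopic
into the half-plane $\im t>1$. This half-plane does not meet the rays of
the posts, which point downward. Hence $W_{2k}$ contains no letter of a
post, contradicting Lemma \ref{lem:guards}.
\end{proof}

\section{Proof of the main result}
\label{sec:proof}

\subsection{Conjugacy and asphericity}
The linear factors of $Q_n^{\pm}$ are defined over the field
$\Q(e^{2\pi i/(99n)})$. The automorphism $\zeta\mapsto\zeta^{10}$ of
$\Q(\zeta)$ extends to this field. Since $10A=A$ and $10B^+=B^-$, any such
extension sends $Q_n^+$ to $Q_n^-$. It therefore induces a bijection
$\ca_n^+\to\ca_n^-$ that preserves linear dependence. This proves part (1)
of Theorem \ref{th:main}. Part (2) follows from
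Propositions \ref{prop:crit} and \ref{prop:stab}.

\subsection{A free abelian subgroup}
The fundamental group of an aspherical $2$-complex cannot contain $\Z^3$.
Part (3) is thus a consequence of the next result.

\begin{prop}
\label{prop:Z3}
For every $n\ge1$, the group $\pi_1(X_n^-)$ contains a subgroup isomorphic
to $\Z^3$.
\end{prop}

\begin{proof}
We use the coordinates \eqref{eq:Y} on $Y_n^-$. Let $\Delta$ be the
rectangle
\[
-\hf<\re s<8+\hf,\qquad |\im s|<1 .
\]
The group $\pi_1(\Delta\setminus\Z)$ is free on loops $g_0,\dots,g_8$
around the points $0,\dots,8$. The iterated commutator
\[
\kappa=[\cdots[[g_0,g_1],g_2],\dots,g_8]
\]
is non-trivial, but becomes trivial when any one of the nine punctures is
filled in.

Distinct elements of $\widetilde B^-$ differ by at least $10$. So the
rectangles $\Delta+b$, for $b\in\widetilde B^-$, are pairwise disjoint. As
$s$ traverses $\kappa$, the puncture $s+b$ traverses a translate of
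$\kappa$ inside $\Delta+b$. One of the nine integers in that rectangle is
a multiple of $9$, and so is not a puncture. Hence the loop of $s+b$ is
null-homotopic in $(\Delta+b)\setminus\widetilde A$.

These null-homotopies take place in disjoint rectangles. Together, they
contract the loop of configurations of punctures determined by $\kappa$.
The bundle $Y_n^-$ is therefore trivial over $\kappa$. It follows that
$\kappa$ has a lift $\widetilde\kappa\in\pi_1(Y_n^-)$ which commutes with
the fundamental group of the fiber.

Let $K$ be the image of the fiber group in $\pi_1(X_n^-)$. It is a normal
subgroup, and does not depend on the choice of fiber. The projection
\[
X_n^-\longrightarrow\{x\in\C: x^{99n}\ne1\}
\]
kills $K$. It sends $\widetilde\kappa$ to an element of infinite order,
because the inclusion of $\Delta\setminus\Z$ in the target is injective on
fundamental groups. It remains to find a subgroup $\Z^2$ of $K$.

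Exactly $9n+1$ of the lines pass through the origin of $\C^2$, namely
$y=0$ and the factors of the polynomials $y^n-\zeta^bx^n$. Work in a small
ball about the origin, and choose a point $(x_1,y_1)$ in it with
$0<|x_1|<|y_1|$. The loop $\theta\mapsto e^{i\theta}(x_1,y_1)$ is central
in the fundamental group of the local complement. Since the line $x=0$ has
not been removed, this loop is homotopic there to the loop
$\omega\colon\theta\mapsto(x_1,e^{i\theta}y_1)$, which lies in a fiber.
Thus $\omega$ commutes with a meridian $\mu$ of $y=0$ taken in the same
fiber and the same ball.

The group $H_1(X_n^-,\Z)$ is freely generated by the meridians of the
lines. In it, $\mu$ is one basis element, while $\omega$ is a sum of
$9n+1$ of them. Hence $\mu$ and $\omega$ generate a subgroup $\Z^2$ of $K$.
Together with $\widetilde\kappa$, they generate $\Z^3$.
\end{proof}

This completes the proof of Theorem \ref{th:main}.

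\section{Topological interpretations}
\label{sec:top}

\subsection{Higher rank}
Fix $n$ as in Theorem \ref{th:main}(2). For $\ell>3$, multiply $Q_n^{\pm}$
by $\ell-3$ new coordinates. The two lattices remain isomorphic, and each
complement is multiplied by a torus, which does not affect asphericity.
This proves Corollary \ref{cor:ranks}.

\subsection{Conjugate varieties}
Serre \cite{Se} showed that conjugate varieties need not be homeomorphic.
The surfaces $X_n^+$ and $X_n^-$ arise from two embeddings in $\C$ of the
field of definition of one affine surface. By the comparison theorem for
the \'etale fundamental group \cite{SGA}, their fundamental groups have
isomorphic profinite completions. Theorem \ref{th:main} and
Proposition \ref{prop:Z3} now give the following.

\begin{corollary}
There are two conjugate complements of affine line arrangements, exactly
one of which is aspherical. Their fundamental groups have isomorphic
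profinite completions. One of these groups has a finite $2$-dimensional
classifying space, while the other contains $\Z^3$.
\end{corollary}

In particular, the intersection lattice does not determine the
cohomological dimension of the group of an arrangement.

\begin{remark}
The arrangements $\ca_n^+$ and $\ca_n^-$ have isomorphic Orlik--Solomon
algebras. They therefore share the holonomy Lie algebra, the homotopy Lie
algebra, and the homotopy module of \cite{DS}. These graded invariants,
even together with the profinite completion of the fundamental group, do
not decide whether the higher homotopy groups of the complement vanish.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACGM} E.~Artal Bartolo, J.~I. Cogolludo-Agust\'in,
B.~Guerville-Ball\'e, M.~Marco-Buzun\'ariz,
\emph{An arithmetic Zariski pair of line arrangements with non-isomorphic
fundamental group}, RACSAM \textbf{111} (2017), 377--402.

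\bibitem{Bes} D.~Bessis,
\emph{Finite complex reflection arrangements are $K(\pi,1)$},
Ann. of Math. \textbf{181} (2015), 809--904.

\bibitem{BBF} M.~Bestvina, K.~Bromberg, K.~Fujiwara,
\emph{Constructing group actions on quasi-trees and applications to mapping
class groups}, Publ. Math. IH\'ES \textbf{122} (2015), 1--64.

\bibitem{BD} M.~Bestvina, R.~Dickmann, G.~Domat, S.~Kwak, P.~Patel,
E.~Stark, \emph{Free products from spinning and rotating families},
Enseign. Math. \textbf{69} (2023).

\bibitem{CMM} M.~Clay, J.~Mangahas, D.~Margalit,
\emph{Right-angled Artin groups as normal subgroups of mapping class
groups}, Compos. Math. \textbf{157} (2021), 1807--1852.

\bibitem{CL} D.~E. Cohen, R.~C. Lyndon,
\emph{Free bases for normal subgroups of free groups},
Trans. Amer. Math. Soc. \textbf{108} (1963), 526--537.

\bibitem{Da} F.~Dahmani,
\emph{The normal closure of big Dehn twists and plate spinning with
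rotating families}, Geom. Topol. \textbf{22} (2018), 4113--4144.

\bibitem{De} P.~Deligne,
\emph{Les immeubles des groupes de tresses g\'en\'eralis\'es},
Invent. Math. \textbf{17} (1972), 273--302.

\bibitem{DS} G.~Denham, A.~I. Suciu,
\emph{On the homotopy Lie algebra of an arrangement},
Michigan Math. J. \textbf{54} (2006), 319--340.

\bibitem{FR85} M.~Falk, R.~Randell,
\emph{The lower central series of a fiber-type arrangement},
Invent. Math. \textbf{82} (1985), 77--88.

\bibitem{FR86} M.~Falk, R.~Randell,
\emph{On the homotopy theory of arrangements},
in: Complex analytic singularities, Adv. Stud. Pure Math. \textbf{8},
101--124.

\bibitem{FR00} M.~Falk, R.~Randell,
\emph{On the homotopy theory of arrangements, II},
in: Arrangements---Tokyo 1998, Adv. Stud. Pure Math. \textbf{27} (2000),
93--125.

\bibitem{FM} B.~Farb, D.~Margalit,
\emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

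\bibitem{SGA} A.~Grothendieck,
\emph{Rev\^etements \'etales et groupe fondamental (SGA 1)},
Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem{Ha} A.~Hattori,
\emph{Topology of $\C^n$ minus a finite number of affine hyperplanes in
general position}, J. Fac. Sci. Univ. Tokyo \textbf{22} (1975), 205--219.

\bibitem{LLM} T.~Le, C.~Lowen, J.~McCullough,
\emph{Koszul Orlik--Solomon algebras from non-supersolvable arrangements},
arXiv:2609.03836.

\bibitem{MM} H.~Masur, Y.~Minsky,
\emph{Geometry of the complex of curves II: hierarchical structure},
Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem{OT} P.~Orlik, H.~Terao,
\emph{Arrangements of hyperplanes}, Grundlehren Math. Wiss. \textbf{300},
Springer, 1992.

\bibitem{PS} S.~Papadima, A.~I. Suciu,
\emph{Higher homotopy groups of complements of complex hyperplane
arrangements}, Adv. Math. \textbf{165} (2002), 71--100.

\bibitem{PY} S.~Papadima, S.~Yuzvinsky,
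\emph{On rational $K[\pi,1]$ spaces and Koszul algebras},
J. Pure Appl. Algebra \textbf{144} (1999), 157--167.

\bibitem{Ry} G.~Rybnikov,
\emph{On the fundamental group of the complement of a complex hyperplane
arrangement}, Funct. Anal. Appl. \textbf{45} (2011), 137--148.

\bibitem{Se} J.-P. Serre,
\emph{Exemples de vari\'et\'es projectives conjugu\'ees non
hom\'eomorphes}, C. R. Acad. Sci. Paris \textbf{258} (1964), 4194--4196.

\bibitem{Su} A.~I. Suciu,
\emph{Profinite completions and cohomology jump loci}, arXiv:2609.38675.

\bibitem{Te} H.~Terao,
\emph{Modular elements of lattices and topological fibration},
Adv. Math. \textbf{62} (1986), 135--154.

\end{thebibliography}

\end{document}
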